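\documentclass{article}
\usepackage{amsmath,amssymb,amsthm,fullpage,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{innercustomthm}{}
\newenvironment{customthm}[1]
{\renewcommand\theinnercustomthm{#1}\innercustomthm}
{\endinnercustomthm}

\newcommand{\N}{\mathbb N}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\cd}{\operatorname{cd}}

\title{Constructing groups of type $FP$ over $\Q$ that contain every finite group}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We construct finitely presented groups of type $FP(\Q)$ that contain every finite group. This answers a question of Leary and Nucinkis. The same groups disprove a conjecture of Chatterji and Mislin on Euler characteristics.
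\end{abstract}

\section{Introduction}

This paper concerns the following finiteness conditions.

\begin{definition}
A group $G$ is of \emph{type $FP(R)$} if the trivial $RG$-module $R$ has a resolution
$$0\to P_n\to\dots\to P_0\to R\to 0$$
by finitely generated projective modules. It is of \emph{type $FL(R)$} if the $P_i$ can be chosen to be free.
\end{definition}

Groups of type $FP(\Z)$ are torsion-free. Groups of type $FP(\Q)$ need not be, since they include all groups that act properly and cocompactly on contractible complexes. One can ask how much torsion they may contain.

P.~Kropholler proved that if $G$ is of type $FP_\infty(\Z)$ and $\cd_\Q G$ is finite, then there is a bound on the orders of the finite subgroups of $G$ \cite{PK}. Leary and Nucinkis showed that it is enough for $G$ to be of type $FP_n(\Z)$, where $n=\cd_\Q G$ \cite{LN01}. Either hypothesis implies that $G$ is of type $FP(\Q)$, and they asked whether this condition alone gives a bound.

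Two families of examples come close to deciding the question. Houghton's groups contain every finite group, have finite rational cohomological dimension, and can be of type $F_k$ for any given $k$ \cite{Br87}. However, they are not of type $FP(\Q)$. There are also groups of type $FP(\Q)$ with infinitely many conjugacy classes of finite subgroups \cite{LN03}, and even of elements of a given finite order \cite{Le05}. These groups are virtually torsion-free, so their torsion is bounded.

We show that there is no bound in general.

\begin{customthm}{Theorem \ref{thm:main}}
For every $n\geq 2$ there is a group $G$ with the following properties:
\begin{enumerate}
\item $G$ is of type $FL(\Q)$ and $\cd_\Q G=n$;
\item $G$ is of type $F_{n-1}$;
\item $G$ contains a copy of every finite group;
\item every non-trivial element of finite order in $G$ has finite centraliser.
\end{enumerate}
\end{customthm}

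By the theorem of Leary and Nucinkis, type $F_{n-1}$ cannot be improved to type $FP_n(\Z)$. In particular, two is the least possible dimension of an example, and three is the least possible dimension of a finitely presented one.

The last property has a further consequence. A group $G$ of type $FP(\C)$ has a complete Euler characteristic $E(G)$. This is the function on conjugacy classes given by the alternating sum of the Hattori--Stallings ranks of the $P_i$. Brown proposed that, under suitable finiteness hypotheses, its value at an element $s$ of finite order is the Euler characteristic of the centraliser $C_G(s)$, and he proved this in many cases \cite{Br82}. Chatterji and Mislin conjectured that
\begin{equation}\label{eq:CM}
E(G)(s)=\chi^{(2)}(C_G(s))
\end{equation}
for every group of type $FP(\C)$ in which the centralisers of elements of finite order have finite $L^2$-Betti numbers \cite{CM}.

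\begin{customthm}{Corollary \ref{cor:euler}}
There is a finitely presented group satisfying these hypotheses for which \eqref{eq:CM} fails at every non-trivial element of finite order.
\end{customthm}

We also obtain rational Poincar\'e duality groups with unbounded torsion.

\begin{customthm}{Corollary \ref{cor:manifold}}
For every $d\geq 7$ there is a closed $d$-manifold whose universal cover is $\Q$-acyclic and whose fundamental group contains every finite group.
\end{customthm}

Our starting point is the construction of R.~Kropholler \cite{RK}, which builds on \cite{BB,Le18a}. Given a finite flag complex $L$, it produces a cube complex with a height function, in which a regular cover of $L$ is prescribed independently at each integer height. The deck groups of these covers become vertex stabilisers. The resulting group acts freely and cocompactly on a level set, and this level set is $\Q$-acyclic if all the covers are. Thus a single finite complex can record infinitely many independent choices.

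In that setting each stabiliser acts cocompactly on its own cover, so if the cover is $\Q$-acyclic then the stabiliser is already of type $FP(\Q)$. We remove this restriction by twisting the height function. The links at different heights then join up to form an infinite complex, and a cover of this complex can still be prescribed freely. Theorem \ref{thm:twist} and Proposition \ref{prop:group} give the following.

\begin{customthm}{Construction}
Let $\hat L$ be a connected regular $\Z^m$-cover of a finite $n$-dimensional complex. There is a finite complex $Y$ of dimension at most $n$ with the following property. For every regular cover $K$ of $\hat L$, with deck group $H$, there is a regular cover of $Y$ whose deck group $G$ contains $H$ and whose reduced homology is $\Z G\otimes_{\Z H}\tilde H_*(K)$.
\end{customthm}

We apply this to a periodic complex made of acyclic blocks. Choosing a cover allows us to decide, for each block separately, whether it should behave as a simplex. In this way we determine the subgroups of groups of type $FP(\Q)$.

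\begin{customthm}{Theorem \ref{thm:embed}}
Let $R$ be a subring of $\Q$ and let $n\geq2$. Every countable group $H$ with $\cd_R H\leq n$ embeds in a group $G$ of type $FL(R)$ with $\cd_R G\leq n$.
\end{customthm}

Leary embedded every countable group in a group of type $FP_2(\Z)$ \cite{Le18b}. Bartholdi and Mikhailov recently improved this to $FP_\infty(\Z)$ \cite{BM}, using in part an argument from \cite{OAI}. By P.~Kropholler's theorem, such an overgroup has infinite rational cohomological dimension as soon as it has unbounded torsion. The closest earlier result that preserves dimension is Sapir's embedding theorem for recursive aspherical presentations \cite{Sap}, which concerns torsion-free groups.

Several ingredients are adapted from other sources. Bestvina--Brady groups of infinite complexes with a cocompact $\Z$-action, with the untwisted height function, appear in \cite{Le05}. Our blocks are a relative form of the Kan--Thurston construction, and use the doubling argument of \cite{BDH,Mau}; see also \cite{Le13}. We assemble them as in relative hyperbolisation \cite{DJW}. To obtain finite presentations we simulate a machine, as in many proofs of Higman's embedding theorem. This last step is not needed for the case $n=2$ of Theorem \ref{thm:main}.

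\section{Preliminaries}

\subsection{Aspherical and acyclic complexes}

Complexes are CW complexes, not necessarily connected, and attaching maps are cellular. A complex is \emph{aspherical} if each of its components is. A map is \emph{$\pi_1$-injective} if it is so at every base point. We write $A\cup_C B$ for the homotopy pushout of $A\leftarrow C\to B$. When $C$ is a subcomplex of $A$ or $B$ we use the ordinary pushout. We write $Y/K$ for $\{\mathrm{pt}\}\cup_K Y$.

Every complex is homotopy equivalent to a simplicial complex of the same dimension, which may be taken finite or countable if the original is \cite[Theorem 2C.5]{Hat}. We also use the following two standard facts. For the first, see \cite{SW}.

\begin{lemma}\label{lem:glue}
Suppose that $A$, $B$ and $C$ are aspherical and that $C\to A$ and $C\to B$ are $\pi_1$-injective. Then $A\cup_C B$ is aspherical, and the maps from $A$ and $B$ to it are $\pi_1$-injective.
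\end{lemma}

\begin{lemma}\label{lem:cone}
Let $Y^+$ be obtained from $Y$ by coning off a family of maps from acyclic complexes. Then $Y\to Y^+$ is a homology isomorphism for all local coefficients on $Y^+$. If all the maps are trivial on $\pi_1$, it is a homotopy equivalence.
\end{lemma}

\begin{proof}
Local coefficients are constant on each cone, so the relative homology vanishes by excision. In the second case $Y\to Y^+$ is also an isomorphism on $\pi_1$.
\end{proof}

Throughout, $P$ denotes the presentation complex of Higman's group
$$\Gamma=\langle a_i\ (i\in\Z/4)\mid a_i^{-1}a_{i+1}a_i=a_{i+1}^2\rangle .$$
This is an aspherical, acyclic $2$-complex \cite{DV}. We write $g$ for the loop $a_0$, which has infinite order.

\subsection{Admissible maps}

The next definition expresses the freedom to choose a vertex stabiliser. It is a topological relative of the congruence extension property used in \cite{Sap}.

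\begin{definition}
A map $K\to Y$ is \emph{admissible} if, for every aspherical complex $Z$ and every map $K\to Z$, the complex $Z\cup_K Y$ is aspherical and $Z\to Z\cup_K Y$ is $\pi_1$-injective.
\end{definition}

This property is unchanged if we replace $K$, $Y$ and the map by homotopy equivalent ones. It is also preserved if we discard components of $Y$ that miss the image of $K$.

\begin{lemma}\label{lem:adm}\leavevmode
\begin{enumerate}
\item Composites of admissible maps are admissible. So is the inclusion of $Y_0$ in the union of a chain of admissible inclusions $Y_0\subset Y_1\subset\cdots$.
\item If $K\to Y$ is admissible and $K\to K'$ is any map, then $K'\to K'\cup_K Y$ is admissible.
\item Adding aspherical components or attaching $1$-cells gives an admissible inclusion.
\item Let $K\subset Y$ be admissible. Let $C$ and $B$ be aspherical, and let $C\to B$ and $C\to Y$ be maps such that $C\to B$ and $C\to Y/K$ are $\pi_1$-injective. Then $K\to Y\cup_C B$ is admissible.
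\end{enumerate}
\end{lemma}

\begin{proof}
Parts (1) and (2) follow from associativity of pushouts, together with compactness of spheres and discs in the case of a chain. Part (3) is clear. For (4), collapsing $Z$ gives a map $Z\cup_K Y\to Y/K$. Hence $C\to Z\cup_K Y$ is $\pi_1$-injective, and Lemma \ref{lem:glue} applies.
\end{proof}

We write $BH$ for a classifying space of a group $H$, and $EH$ for its universal cover. Given a map $K\to BH$, we write $K_H$ for the pullback of $EH$ to $K$.

\begin{proposition}\label{prop:group}
Let $K\to Y$ be an admissible map of connected finite-dimensional complexes. Let $K\to BH$ be any map, and put $G=\pi_1(BH\cup_K Y)$.
\begin{enumerate}
\item $H$ is a subgroup of $G$. If $\pi_1K\to H$ is an isomorphism, then so is $\pi_1Y\to G$.
\item For every ring $R$ and every $i$ we have $\tilde H_i(Y_G;R)\cong RG\otimes_{RH}\tilde H_i(K_H;R)$.
\item If $s\in G$ is non-trivial and of finite order, then $C_G(s)$ lies in a conjugate of $H$.
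\end{enumerate}
\end{proposition}

\begin{proof}
By admissibility we may take $BG=BH\cup_K Y$, and $H\leq G$. The rest of (1) is van Kampen's theorem.

Use mapping cylinders to make all the maps inclusions. The preimage of $BH$ in $EG$ is a disjoint union of copies of $EH$, indexed by $G/H$. By excision,
$$H_{i+1}(EG,Y_G;R)\cong RG\otimes_{RH}H_{i+1}(EH,K_H;R).$$
Since $EG$ and $EH$ are contractible, this gives (2).

For (3) we use an argument of Serre; see \cite{Hue}. The chain complex of $EG$ relative to the preimage of $BH$ is a bounded complex of free $\Z G$-modules. Its only homology is the kernel of the augmentation $\Z[G/H]\to\Z$, so this kernel has finite projective dimension. Let $C\leq\langle s\rangle$ have prime order $p$. On Tate cohomology we get
$$\hat H^0(C;\Z[G/H])\cong\hat H^0(C;\Z)=\Z/p\Z.$$
The left side has one summand $\Z/p\Z$ for each fixed point of $C$ in $G/H$. So there is exactly one fixed point. As $C_G(s)$ centralises $C$, it fixes this point too.
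\end{proof}

\subsection{Dual cones and Salvetti complexes}

Let $L$ be a finite flag complex with vertex set $V$. For a non-empty simplex $\sigma$, let $L_\sigma$ be the subcomplex of the barycentric subdivision spanned by the barycentres of the simplices that contain $\sigma$. It is a cone on $\partial L_\sigma=\bigcup_{\tau\supsetneq\sigma}L_\tau$, and has dimension at most $\dim L-\dim\sigma$. The cones $L_v$ for $v\in V$ cover $L$. For $\sigma\subset V$, the intersection $\bigcap_{v\in\sigma}L_v$ is $L_\sigma$ if $\sigma$ is a simplex, and is empty otherwise.

Write $T=\R/\Z$, and let $T^\sigma\subset T^V$ be the coordinate subtorus given by $\sigma$. The \emph{Salvetti complex} $S_L$ is the union of the $T^\sigma$ over all simplices, including the empty one. It is non-positively curved and hence aspherical; see \cite{BB}. If $N$ is a full subcomplex of $L$, then $N$ is flag and coordinate projection retracts $S_L$ onto $S_N$.

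\section{Twisting the height function}

Let $L$ be a finite flag complex of dimension $n$. Define
$$W=\{(p,x)\in L\times T^V\mid x_v=0\text{ unless }p\in L_v\}=\bigcup_{\sigma\neq\emptyset}L_\sigma\times T^\sigma .$$
We identify $L$ with $L\times\{0\}\subset W$. Projection to the second factor gives a map $W\to S_L$ that sends $L$ to the vertex.

Given a map $\alpha\colon L\to T$, define the \emph{twisted height function}
$$f_\alpha\colon W\to T,\qquad f_\alpha(p,x)=\alpha(p)+\sum_{v\in V}x_v .$$
Let $W_\alpha$ be the pullback of the cover $\R\to T$ along $f_\alpha$.

We note the relation with \cite{RK}, although we will not use it. When $\alpha=0$, the space $W_\alpha$ is homotopy equivalent to the quotient of a Bestvina--Brady level set. The preimage of $L$ in it is $\Z\times L$, with one link for each height. Attaching a classifying space for a quotient of $\pi_1L$ to each of these links gives the groups of \cite{RK}. For general $\alpha$, the preimage of $L$ is an arbitrary infinite cyclic cover of $L$.

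\begin{lemma}\label{lem:finite}
The space $W_\alpha$ is homotopy equivalent to a finite complex of dimension at most $n$.
\end{lemma}

\begin{proof}
Build $W$ by adding the pieces $L_\sigma\times T^\sigma$ in order of decreasing dimension of $\sigma$. Each piece meets the union of the earlier ones in $\partial L_\sigma\times T^\sigma$.

Since $L_\sigma$ is contractible, the restriction of $f_\alpha$ to this piece is homotopic to the sum of the coordinates. As $\sigma$ is non-empty, the corresponding cover of $T^\sigma$ is $T^{\dim\sigma}\times\R$. Thus $W_\alpha$ is built by attaching the pairs
$$(L_\sigma,\partial L_\sigma)\times T^{\dim\sigma}\times\R .$$
Up to homotopy we may drop the factor $\R$. Each step then attaches finitely many cells of dimension at most $(n-\dim\sigma)+\dim\sigma$.
\end{proof}

\begin{lemma}\label{lem:coveradm}
Let $\hat W$ be any cover of $W$, and let $\hat L\subset\hat W$ be the preimage of $L$. Then $\hat L\to\hat W$ is admissible.
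\end{lemma}

\begin{proof}
List the vertices of $L$ as $v_1,\dots,v_r$. Let $W_i\subset W$ be the set where $x_{v_j}=0$ for all $j>i$. Thus $W_0=L$ and $W_r=W$. Put
$$C=W_{i-1}\cap(L_{v_i}\times T^V).$$
Then $W_i=W_{i-1}\cup_C B$, where $B=C\times T$ and the new circle is the coordinate $x_{v_i}$.

Let $N$ be the subcomplex spanned by the neighbours $v_j$ of $v_i$ with $j<i$. Since $L$ is flag, $\sigma\cup\{v_i\}$ is a simplex for each $\sigma\in N$. Therefore
$$C=\bigcup_{\sigma}L_{\sigma\cup\{v_i\}}\times T^\sigma,$$
where $\sigma$ runs over the simplices of $N$, including the empty one. Under the projection $C\to S_N$, the preimage of the open cell indexed by $\sigma$ is the product of that cell with the contractible complex $L_{\sigma\cup\{v_i\}}$. By induction over the cells of $S_N$, the projection is a homotopy equivalence. So $C$ and $B$ are aspherical, and both $C\to B$ and $C\to S_L$ are $\pi_1$-injective.

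Denote preimages in $\hat W$ by hats. Then $\hat W_i=\hat W_{i-1}\cup_{\hat C}\hat B$, the spaces $\hat C$ and $\hat B$ are aspherical, and $\hat C\to\hat B$ is $\pi_1$-injective. The $\pi_1$-injective map $\hat C\to S_L$ factors through $\hat W_{i-1}/\hat L$. Lemma \ref{lem:adm}(4) now shows, by induction on $i$, that $\hat L\to\hat W_i$ is admissible.
\end{proof}

In what follows, a \emph{$\Z^m$-cover} is a principal $\Z^m$-bundle. It need not be connected.

\begin{theorem}\label{thm:twist}
Let $\hat L$ be a $\Z^m$-cover of a finite complex $L$ of dimension at most $n$. Then there is an admissible map from $\hat L$ to a finite complex of dimension at most $n$.
\end{theorem}

\begin{proof}
We use induction on $m$. For $m=0$ take the identity.

We may assume that $L$ is a flag complex. The cover is classified by a map $(\alpha,\alpha')\colon L\to T\times T^{m-1}$. Extend this to $W$ by
$$(p,x)\mapsto(f_\alpha(p,x),\alpha'(p)),$$
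and let $\hat W$ be the corresponding $\Z^m$-cover. The preimage of $L$ in $\hat W$ is $\hat L$, so $\hat L\to\hat W$ is admissible by Lemma \ref{lem:coveradm}.

Now $\hat W$ is a $\Z^{m-1}$-cover of $W_\alpha$. By Lemma \ref{lem:finite} and the inductive hypothesis, it has an admissible map to a finite complex of dimension at most $n$. Compose the two maps.
\end{proof}

We will need a version for actions that are not free.

\begin{corollary}\label{cor:periodic}
Let $\Z^m$ act on a complex $X$ with finitely many orbits of cells. Suppose that the stabiliser of each cell $e$ fixes it pointwise and has rank at most $n-\dim e$. Then there is an admissible map from $X$ to a finite complex of dimension at most $n$.
\end{corollary}

\begin{proof}
The diagonal action on $X\times\R^m\simeq X$ is free. The quotient is built from one piece $(D^k,S^{k-1})\times\R^m/\Lambda$ for each orbit of $k$-cells, where $\Lambda$ is the stabiliser. The space $\R^m/\Lambda$ is homotopy equivalent to a torus of dimension at most $n-k$. So the quotient is homotopy equivalent to a finite complex of dimension at most $n$, and Theorem \ref{thm:twist} applies.
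\end{proof}

\section{Acyclic cones}

The inclusion of a complex in its cone is usually not admissible. In this section we construct an admissible substitute of the same dimension.

\begin{proposition}\label{prop:cone}
Let $M$ be a non-empty finite complex. There is a finite acyclic complex $D(M)\supset M$, of dimension at most $\dim M+1$, such that the inclusion is admissible.

Moreover, there are finitely many maps $P\to D(M)$ whose images normally generate $\pi_1D(M)$, and each of which is $\pi_1$-injective as a map to $D(M)/M$.
\end{proposition}

We call these maps the \emph{switches} of $D(M)$.

\begin{proof}
If $M'\to M$ is a homotopy equivalence from a finite simplicial complex of the same dimension, we can take $D(M)=M\cup_{M'}D(M')$. So assume that $M$ is simplicial.

For each subcomplex $L\subset M$ we define finite complexes $D(L)\supset L$ and $U(L)$, and a map $u\colon D(L)\to U(L)$ sending $L$ to the base point. These will be compatible with inclusions. Let $D(\emptyset)$ and $U(\emptyset)$ be points. The latter is the base point of every $U(L)$.

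Let $\sigma$ be a simplex, and suppose that everything is defined for $\partial\sigma$. Put $C_\sigma=\sigma\cup_{\partial\sigma} D(\partial\sigma)$. Extend $u$ to a map $u_\sigma\colon C_\sigma\to U(\partial\sigma)$ by sending $\sigma$ to the base point. We make the following definitions.
\begin{itemize}
\item $D(\sigma)$ is the mapping cylinder of $u_\sigma$. Its near end $C_\sigma$ contains $\sigma$ and $D(\partial\sigma)$.
\item $U(\sigma)$ is obtained from $U(\partial\sigma)$ by attaching $C_\sigma\times P$ along $u_\sigma\colon C_\sigma\times\{*\}\to U(\partial\sigma)$.
\item The map $u\colon D(\sigma)\to U(\sigma)$ sends $(x,r)\in C_\sigma\times[0,1]$ to $(x,g(r))\in C_\sigma\times P$. On the copy of $U(\partial\sigma)$ at the far end it is the inclusion.
\end{itemize}
In general, $D(L)$ and $U(L)$ are the unions of these pieces. That is, if $L'$ is obtained from $L$ by adding one simplex $\sigma$, then
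$$D(L')=D(L)\cup_{D(\partial\sigma)}D(\sigma),\qquad U(L')=U(L)\cup_{C_\sigma}(C_\sigma\times P).$$

By induction, $\dim D(L)\leq\dim L+1$ and $\dim U(L)\leq\dim L+2$. Since $C_\sigma\to C_\sigma\times P$ is a homology isomorphism, every $U(L)$ is acyclic. Hence $D(\sigma)\simeq U(\partial\sigma)$ is acyclic, and by Mayer--Vietoris so is every $D(L)$.

Write $\bar D(L)=D(L)/L$, so that $\bar D(\emptyset)$ consists of two points. We prove the following by induction on the number of simplices of $L$.
\begin{enumerate}
\item[(a)] $\bar D(L)$ and $U(L)$ are aspherical. For $L_0\subset L$, the maps $\bar D(L_0)\to\bar D(L)$ and $U(L_0)\to U(L)$ are $\pi_1$-injective.
\item[(b)] The map $u\colon\bar D(L)\to U(L)$ is $\pi_1$-injective.
\end{enumerate}

Let $L'=L\cup\sigma$ as above. Collapsing $\sigma$ gives a homotopy equivalence $C_\sigma\to\bar D(\partial\sigma)$. So by induction $C_\sigma$ is aspherical, and its maps to $\bar D(L)$, $U(\partial\sigma)$ and $U(L)$ are $\pi_1$-injective. We have
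\begin{equation}\label{eq:step}
\bar D(L')=\bar D(L)\cup_{C_\sigma}U(\partial\sigma).
\end{equation}
Lemma \ref{lem:glue} shows that $\bar D(L')$ and $U(L')$ are aspherical, and that $\bar D(L)$ and $U(L)$ are $\pi_1$-injective in them. Any proper subcomplex of $L'$ omits some maximal simplex, which we may take as $\sigma$. This proves (a).

For (b), suppose first that $\dim\sigma\geq1$, so that $C_\sigma$ is connected. Put $C=\pi_1C_\sigma$. The map in question is
$$\pi_1\bar D(L)*_C\pi_1U(\partial\sigma)\longrightarrow\pi_1U(L)*_C(C\times\Gamma).$$
It embeds the first factor in $\pi_1U(L)$ and the second in $g\,\pi_1U(L)\,g^{-1}$, and it is the identity on $C$. A reduced word $a_1b_1a_2b_2\cdots$ is sent to $a_1\,g\,b_1\,g^{-1}a_2\,g\,b_2\,g^{-1}\cdots$, which is again reduced. So the map is injective.

If $\sigma$ is a vertex, then $\bar D(L')$ is $\bar D(L)$ with an arc attached, and $U(L')=U(L)\vee P\vee P$. The arc is sent to a loop representing $g_1g_2^{-1}$, where $g_1$ and $g_2$ are the two new copies of $g$. Injectivity follows from the normal form for free products. This proves (b).

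Since $(M\cup D(L))/M=\bar D(L)$, Lemma \ref{lem:adm}(4) shows, one simplex at a time, that $M\to M\cup D(L)$ is admissible. Taking $L=M$ gives the first statement.

By van Kampen's theorem, $\pi_1D(M)$ is generated by the images of the groups $\pi_1D(\sigma)\cong\pi_1U(\partial\sigma)$. Each $\pi_1U(\partial\sigma)$ is normally generated by finitely many subcomplexes $\{x\}\times P\subset C_\tau\times P$ with $\tau\subset\partial\sigma$. These are $\pi_1$-injective in $U(\partial\sigma)$, which is $\pi_1$-injective in $\bar D(M)$ by \eqref{eq:step} and (a). We take them as the switches.
\end{proof}

\section{One finite complex with many covers}

Fix $n\geq2$. Let $J$ be the join of $n+1$ copies of the discrete set $\Z$, indexed by $0,\dots,n$. The group $\Z^{n+1}$ acts on $J$ by translating each copy separately. The \emph{type} of a simplex is the set $I\subset\{0,\dots,n\}$ of copies that it meets. Simplices of type $I$ form one orbit, and their stabilisers have rank $n+1-|I|$.

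The barycentric subdivision of any countable simplicial complex of dimension at most $n$ embeds in $J$. Indeed, we can send the barycentres of the $i$-simplices injectively into the $i$th copy of $\Z$.

{\bf Construction of $X$:} We replace each simplex $\sigma$ of $J$ by a finite acyclic \emph{block} $B_\sigma$. For a subcomplex $K\subset J$, write $B(K)$ for the union of the blocks of its simplices. Set
$$B_\sigma=\sigma\quad\text{if }\dim\sigma\leq1,\qquad B_\sigma=D(B(\partial\sigma))\quad\text{if }\dim\sigma\geq 2,$$
making the same choice for all simplices of the same type. Let $X=B(J)$.

The group $\Z^{n+1}$ acts on $X$ with finitely many orbits of cells. Since $\dim B_\sigma\leq\dim\sigma$, the action satisfies the hypothesis of Corollary \ref{cor:periodic}. As simplices are contractible, the identity of the $1$-skeleton of $J$ extends to a map $t\colon X\to J$ with $t(B_\sigma)\subset\sigma$ for all $\sigma$.

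\begin{lemma}\label{lem:blocks}
Let $K$ be a subcomplex of $J$.
\begin{enumerate}
\item The inclusion $B(K)\to X$ is admissible. In particular, $X$ is aspherical.
\item The map $t\colon B(K)\to K$ is a homology isomorphism for all local coefficients on $K$.
\item If $K$ is connected, then $\pi_1B(K)\to\pi_1K$ is onto, and its kernel is normally generated by the images of the groups $\pi_1B_\sigma$ with $\sigma\in K$.
\end{enumerate}
\end{lemma}

\begin{proof}
For (1), add the missing blocks in order of dimension. Each step adds a vertex, adds an edge, or is a pushout of an admissible inclusion $B(\partial\sigma)\to B_\sigma$. So Lemma \ref{lem:adm} applies. The case $K=\emptyset$ shows that $X$ is aspherical.

Part (2) follows by induction over skeleta and the five lemma. This is because each block is acyclic and the coefficients are constant on it.

For (3), each block of a simplex of dimension at least two is attached along a connected subcomplex. So after killing the groups $\pi_1B_\sigma$ we obtain a quotient of $\pi_1K^{(1)}$ in which the boundary of every triangle of $K$ is trivial. This quotient maps to $\pi_1K$, compatibly with the maps from $\pi_1K^{(1)}$. Hence it is $\pi_1K$.
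\end{proof}

The next lemma is the usual Eilenberg--Ganea argument.

\begin{lemma}\label{lem:model}
Let $R$ be a subring of $\Q$, and let $H$ be a countable group with $\cd_RH\leq n$. Then $H$ acts freely on a countable complex of dimension at most $n$ that is $(n-2)$-connected and $R$-acyclic.
\end{lemma}

\begin{proof}
Start with the $(n-1)$-skeleton of a countable model for $EH$. Its $(n-1)$st homology with coefficients in $R$ is a countably generated projective $RH$-module. Attach countably many free orbits of $(n-1)$-spheres. By the Eilenberg swindle this module becomes free.

After multiplying by units of $R$, we may assume that the elements of a basis are integral classes. By the Hurewicz theorem they are represented by spheres. Attach a free orbit of $n$-cells along each of them.
\end{proof}

\begin{theorem}\label{thm:embed}
Let $R$ be a subring of $\Q$ and let $n\geq2$. Every countable group $H$ with $\cd_R H\leq n$ embeds in a group $G$ of type $FL(R)$ with $\cd_R G\leq n$.

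Moreover, $G$ is of type $FP_{n-1}(\Z)$, and the centraliser of each non-trivial element of finite order in $G$ lies in a conjugate of $H$.
\end{theorem}

\begin{proof}
Corollary \ref{cor:periodic} gives an admissible map from $X$ to a connected finite complex $Y$ of dimension at most $n$. Note that $Y$ depends only on $n$.

Let $K$ be the quotient by $H$ of the complex from Lemma \ref{lem:model}, with its map $K\to BH$. Up to homotopy, $K$ is a connected subcomplex of $J$. The composite $B(K)\to X\to Y$ is admissible by Lemma \ref{lem:blocks}(1). Apply Proposition \ref{prop:group} to this map and to $B(K)\to K\to BH$. We obtain a group $G\geq H$ satisfying the statement about centralisers.

By Lemma \ref{lem:blocks}(2), the cover $B(K)_H$ has the same homology as $K_H$. Therefore $Y_G$ is $R$-acyclic, and $\tilde H_i(Y_G;\Z)=0$ for $i\leq n-2$. The group $G$ acts freely and cocompactly on $Y_G$, so the cellular chain complex of $Y_G$ gives the required resolutions.
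\end{proof}

Conversely, a subgroup of a group of type $FP(R)$ is countable and has finite cohomological dimension over $R$. So these two conditions characterise such subgroups.

\section{Finite presentations}

The group in Theorem \ref{thm:embed} is obtained from $\pi_1Y$ by killing, among other things, the blocks of the simplices of $K$. There are usually infinitely many of these. We now show that if they can be listed by an algorithm, then finitely many relations suffice to kill them all.

\begin{definition}
A \emph{system of rules} on $\Z^m$ consists of the following data:
\begin{itemize}
\item a finite set of symbols $a$, giving \emph{variables} $a(c)$ for $c\in\Z^m$;
\item a finite set of variables, called \emph{seeds};
\item a set of \emph{rules} $x\wedge x'\Rightarrow y$ between variables, forming finitely many orbits under translation.
\end{itemize}
A variable is \emph{derivable} if it lies in the smallest set that contains the seeds and is closed under the rules. We write $x\Rightarrow y$ for $x\wedge x\Rightarrow y$.
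\end{definition}

\begin{lemma}\label{lem:rules}
Let $S\subset\N^{n+1}$ be recursively enumerable. For some $m\geq n+1$ there is a system of rules on $\Z^m$, with a symbol $a$, such that $a(c)$ is derivable if and only if $c\in S\times\{0\}$.
\end{lemma}

\begin{proof}
A register machine has $m$ registers, each holding an element of $\N$, and finitely many states. There is one halting state $q_{\rm halt}$. Every other state $q$ carries one of two instructions:
\begin{enumerate}
\item[(i)] add one to register $i$ and go to $q'$;
\item[(ii)] if register $i$ is zero, go to $q'$; otherwise subtract one from it and go to $q''$.
\end{enumerate}
There is such a machine which, started in a state $q_0$ with contents $(s,0)$, halts if and only if $s\in S$ \cite{Min}. By adding instructions, we may assume that it does not halt if any of the last $m-n-1$ registers is initially non-zero. We may also assume that it empties all registers before halting.

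Take symbols $z_i$ and $p_i$ for each register, and a symbol $h_q$ for each state. The seeds are the $z_i(0)$ and $h_{q_{\rm halt}}(0)$. Writing $e_i$ for the standard basis vectors, include the rules
$$z_i(c)\Rightarrow z_i(c\pm e_j)\quad(j\neq i),\qquad z_i(c)\Rightarrow p_i(c),\qquad p_i(c)\Rightarrow p_i(c+e_i).$$
Then $z_i(c)$ is derivable exactly when $c_i=0$, and $p_i(c)$ is derivable exactly when $c_i\geq0$. For an instruction of type (i), include
$$p_i(c)\wedge h_{q'}(c+e_i)\Rightarrow h_q(c).$$
For an instruction of type (ii), include
$$z_i(c)\wedge h_{q'}(c)\Rightarrow h_q(c)\qquad\text{and}\qquad h_{q''}(c-e_i)\Rightarrow h_q(c).$$
By induction on the lengths of derivations and of computations, $h_q(c)$ is derivable if and only if $c\in\N^m$ and the machine, started from $(q,c)$, halts with empty registers. Take $a=h_{q_0}$.
\end{proof}

The following complex kills a copy of $P$ when a given loop is killed. It plays a role similar to that of the test groups in the Adian--Rabin theorem.

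\begin{lemma}\label{lem:gate}
There is a finite complex $A\supset P$ of dimension $3$, and a loop $\mu$ in $A$, with the following properties.
\begin{enumerate}
\item The inclusion $P\to A$ is admissible, and $\mu$ has infinite order in $\pi_1(A/P)$.
\item The map $P\to A\cup_\mu D^2$ is trivial on $\pi_1$, and $(A\cup_\mu D^2)/P$ is homotopy equivalent to a graph.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $O$ be the mapping torus of the automorphism $a_i\mapsto a_{i+1}$ of $P$, and let $\mu$ be the loop through the vertex in the circle direction. Then $O$ is aspherical and has the homology of a circle. Killing $\mu$ makes all the $a_i$ equal, and hence trivial. So $O\cup_\mu D^2$ is contractible.

Let $C$ be a disjoint union of copies of $P$, one for each switch of $D(P)$. Map $C$ to $D(P)$ by the switches, and to $O$ by the inclusion of the fibre on each component. Put $A=D(P)\cup_C O$, containing the original copy of $P$ in $D(P)$. Part (1) follows from Lemmas \ref{lem:adm}(4) and \ref{lem:glue}.

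Coning off each switch of $D(P)$ gives a simply connected acyclic complex, which is therefore contractible. Up to homotopy, $A\cup_\mu D^2$ is this complex with its cone points identified. So $A\cup_\mu D^2$ is homotopy equivalent to a graph, and $P$ maps trivially on $\pi_1$. By Lemma \ref{lem:cone}, collapsing $P$ does not change the homotopy type.
\end{proof}

\begin{theorem}\label{thm:effective}
Let $n\geq3$. Let $K$ be a connected simplicial complex of dimension at most $n$ whose simplices can be listed by an algorithm. Then there is an admissible map from $K$ to a finite complex of dimension at most $n$.
\end{theorem}

\begin{proof}
\emph{Step 1: reduction to killing switches.}
Embed the barycentric subdivision of $K$ in $J$ computably, using only even non-negative vertices. Enlarge each of its simplices to an $n$-simplex by adding odd positive vertices that are used nowhere else. This does not change the homotopy type. So we may assume that
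$$K=\bigcup_{s\in S}\sigma(s),$$
where $S\subset\N^{n+1}$ is recursively enumerable and $\sigma(s)$ is the $n$-simplex of $J$ with vertices $s_0,\dots,s_n$.

Let $K^+$ be obtained from $B(K)$ by coning off all the switches of the blocks $B_{\sigma(s)}$ with $s\in S$. The map $t$ extends to a map $K^+\to K$. Every block of $B(K)$ lies in some $B_{\sigma(s)}$, so this map is an isomorphism on $\pi_1$ by Lemma \ref{lem:blocks}(3). It is a homology isomorphism for all local coefficients by Lemmas \ref{lem:blocks}(2) and \ref{lem:cone}. Hence $K^+\simeq K$.

\emph{Step 2: a periodic complex.}
Take the system of rules given by Lemma \ref{lem:rules}. For each variable $x$, let $P_x$ be a copy of $P$, with loop $g_x$. Put
$$X_0=\bigl(X\times\Z^{m-n-1}\bigr)\sqcup\bigsqcup_xP_x .$$
The group $\Z^m$ acts on $X_0$. The blocks of $n$-simplices form a single free orbit, and we denote them by $B_c$ for $c\in\Z^m$. We choose their switches equivariantly.

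Let $x$ and $x'$ be variables and let $p\colon P\to X_0$ be a map. A \emph{gate} with inputs $x,x'$ and target $p$ consists of:
\begin{itemize}
\item an edge $\epsilon$ from the vertex of $P_x$ to the vertex of $P_{x'}$;
\item a copy of $A$, attached along $p$;
\item an annulus joining $\mu$ to the loop $w=g_x\,\epsilon\,g_{x'}\,\epsilon^{-1}$.
\end{itemize}
For each rule $x\wedge x'\Rightarrow y$, attach to $X_0$ a gate with inputs $x,x'$ and target $P_y$. For each $c\in\Z^m$ and each switch $p$ of $B_c$, attach a gate with both inputs $a(c)$ and target $p$. Call the result $X_1$. Let $X_2$ be $X_1$ with $P_x$ coned off for each seed $x$.

The gates and the $P_x$ have dimension at most $3\leq n$, and they form finitely many free orbits. So Corollary \ref{cor:periodic} gives an admissible map $X_1\to Y_1$, where $Y_1$ is finite of dimension at most $n$. Let $Y$ be obtained from $Y_1$ by coning off the finitely many maps $P_x\to Y_1$ with $x$ a seed. Then $Y$ is finite of dimension at most $n$, and $X_2\to Y$ is admissible by Lemma \ref{lem:adm}(2). It remains to find an admissible map from $K^+$ to a complex homotopy equivalent to $X_2$.

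\emph{Step 3: the blocks of $K$ are killed in $X_2$.}
Suppose that a gate has inputs for which $P_x$ and $P_{x'}$ are trivial on $\pi_1$ in $X_2$. Then $w$, and hence $\mu$, is null-homotopic. By Lemma \ref{lem:gate}(2), the target of the gate is trivial on $\pi_1$.

By induction on the length of a derivation, $P_x$ is therefore trivial on $\pi_1$ for every derivable $x$. So are the switches of $B_c$ for $c\in S\times\{0\}$. Let $X_3$ be obtained from $X_2$ by coning off all of these maps, omitting the seeds, which already have cones. By Lemma \ref{lem:cone}, the inclusion $X_2\to X_3$ is a homotopy equivalence.

\emph{Step 4: the inclusion $K^+\to X_3$ is admissible.}
Let $X_0^+\subset X_3$ be the union of $X_0$ and all the cones. It contains $K^+$, lying over $X\times\{0\}$. Its other components are copies of $X$, copies of $P$, and cones, all of which are aspherical. By Lemmas \ref{lem:blocks}(1) and \ref{lem:adm}, the inclusion $K^+\to X_0^+$ is admissible.

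Fix a map from $K^+$ to an aspherical complex $Z$, and put $Z_0=Z\cup_{K^+}X_0^+$. This complex is aspherical, and $Z$ is $\pi_1$-injective in it. Attach the gates one at a time, to obtain $Z_0\subset Z_1\subset\cdots$. We claim that each $Z_i$ is aspherical and that each inclusion is $\pi_1$-injective. This will complete the proof, since the union is $Z\cup_{K^+}X_3$.

Suppose that the claim holds up to $Z_i$. Then $g_x$ is null-homotopic in $Z_i$ if $x$ is derivable, and has infinite order otherwise. Consider the next gate.

If both inputs are derivable, then the target has been coned off in $X_0^+$, so it is null-homotopic. The loop $w$ is null-homotopic too. Up to homotopy, the gate then consists of the edge $\epsilon$ and a copy of $(A\cup_\mu D^2)/P$ attached at two points. By Lemma \ref{lem:gate}(2), this amounts to attaching a graph along finitely many points. So the claim holds for $Z_{i+1}$.

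Now suppose that some input is not derivable. In $\pi_1(Z_i\cup\epsilon)$, the elements $g_x$ and $\epsilon g_{x'}\epsilon^{-1}$ lie in two subgroups that generate their free product. At least one of these elements has infinite order, so $w$ has infinite order. By Lemma \ref{lem:gate}(1), attaching $A$ gives an aspherical complex in which $Z_i\cup\epsilon$ is $\pi_1$-injective. This complex maps to $A/P$, so $\mu$ has infinite order in it. The annulus is thus attached along two loops of infinite order, and Lemma \ref{lem:glue} gives the claim for $Z_{i+1}$.
\end{proof}

\section{Groups that are $FP$ over $\Q$ with unbounded torsion}

Let $\Sigma_k$ denote the symmetric group of degree $k$, and put
$$H=\Z^n*\Sigma_2*\Sigma_3*\Sigma_4*\cdots .$$
This group contains every finite group, and $\cd_\Q H=n$. The centraliser of any non-trivial element of finite order lies in a conjugate of some $\Sigma_k$, so it is finite. We need an effective version of Lemma \ref{lem:model} for $H$.

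\begin{lemma}\label{lem:effmodel}
Let $n\geq3$. There is a connected simplicial complex $K$ of dimension $n$ such that its simplices can be listed by an algorithm, $\pi_1K\cong H$, and the universal cover $\tilde K$ is $(n-2)$-connected and $\Q$-acyclic.
\end{lemma}

\begin{proof}
Fix $k$. Call a finite connected simplicial complex $M$ of dimension at most $n$ \emph{good} if $\pi_1M\cong\Sigma_k$, the universal cover $\tilde M$ is $(n-2)$-connected, and $H_n(\tilde M;\Q)=0$. Good complexes exist: take a simplicial model for a finite $(n-1)$-skeleton of $B\Sigma_k$.

We claim that every good $M$ lies in a good $M'$ such that the inclusion is an isomorphism on $\pi_1$ and induces the zero map
$$H_{n-1}(\tilde M;\Q)\to H_{n-1}(\tilde M';\Q).$$
Let $Q_1=H_{n-1}(\tilde M;\Q)$. Since $\Q\Sigma_k$ is semisimple, there are finitely generated modules $Q_2$ and $Q_3$ such that $Q_1\oplus Q_2$ and $Q_2\oplus Q_3$ are free. Wedge on finitely many $(n-1)$-spheres, so that the homology becomes $Q_1\oplus Q_2\oplus Q_3$. Then attach $n$-cells along spheres representing a basis of $Q_1\oplus Q_2$, as in Lemma \ref{lem:model}. This kills $Q_1$ and creates no rational homology in degree $n$. Using simplicial approximation and simplicial mapping cylinders, we may take the result to be a simplicial complex containing $M$. This proves the claim.

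If a finite complex has finite fundamental group, coset enumeration will eventually construct its universal cover. All the conditions above can then be decided by finite computations. So, by running through all finite simplicial complexes in parallel, we can compute a chain $M_0\subset M_1\subset\cdots$ of good complexes in which each inclusion is as in the claim. This procedure is uniform in $k$.

The union $K_k$ of the chain has fundamental group $\Sigma_k$, and its universal cover is $(n-2)$-connected and $\Q$-acyclic. Let $K$ be the wedge of a triangulated $n$-torus and all the $K_k$. Then $\tilde K$ is a tree of copies of $\R^n$ and of the $\tilde K_k$, glued at points. So it has the required properties.
\end{proof}

We can now prove the main theorem.

\begin{theorem}\label{thm:main}
For every $n\geq 2$ there is a group $G$ with the following properties:
\begin{enumerate}
\item $G$ is of type $FL(\Q)$ and $\cd_\Q G=n$;
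\item $G$ is of type $F_{n-1}$;
\item $G$ contains a copy of every finite group;
\item every non-trivial element of finite order in $G$ has finite centraliser.
\end{enumerate}
\end{theorem}

\begin{proof}
For $n=2$, apply Theorem \ref{thm:embed} to $H$ with $R=\Q$. The resulting group is of type $FP_1(\Z)$, so it is finitely generated. The other properties follow from those of $H$.

For $n\geq3$, let $K$ be the complex of Lemma \ref{lem:effmodel}. Theorem \ref{thm:effective} gives an admissible map from $K$ to a connected finite complex $Y$ of dimension at most $n$. Apply Proposition \ref{prop:group} to this map and to the classifying map $K\to BH$. We find that $G=\pi_1Y$ contains $H$, which gives (3). Part (3) of that proposition gives (4).

The universal cover $\tilde Y=Y_G$ is $\Q$-acyclic, and its reduced integral homology vanishes in degrees at most $n-2$. Its rational chain complex shows that $G$ is of type $FL(\Q)$ with $\cd_\Q G\leq n$. Equality holds because $\Z^n\leq G$. Finally, $\tilde Y$ is $(n-2)$-connected by the Hurewicz theorem, so $G$ is of type $F_{n-1}$.
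\end{proof}

\begin{corollary}\label{cor:euler}
There is a finitely presented group $G$ of type $FP(\C)$ in which the centraliser of every element of finite order is of type $FP(\C)$ and has finite $L^2$-Betti numbers, but for which \eqref{eq:CM} fails at every non-trivial element of finite order.
\end{corollary}

\begin{proof}
Take $G$ from Theorem \ref{thm:main} with $n=3$. The centralisers in question are finite or equal to $G$, so they satisfy the hypotheses. The Hattori--Stallings rank of a free module is supported on the identity. As $G$ is of type $FL(\C)$, we have $E(G)(s)=0$ for all $s\neq1$. However, if $s\neq1$ has finite order, then $\chi^{(2)}(C_G(s))=1/|C_G(s)|$.
\end{proof}

\begin{corollary}\label{cor:manifold}
For every $d\geq 7$ there is a closed $d$-manifold whose universal cover is $\Q$-acyclic and whose fundamental group contains every finite group.
\end{corollary}

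\begin{proof}
Let $Y$ be the finite complex from the proof of Theorem \ref{thm:main} with $n=3$. We may assume that it is simplicial. Embed it in $\R^d$ and let $N$ be a regular neighbourhood.

Davis's reflection group trick \cite[Section 11.1]{Dav} gives a closed $d$-manifold $M$ that retracts onto $N$. This manifold is covered by an increasing union of copies of $\tilde N$, each of which meets the union of its predecessors in a contractible subspace. Since $\tilde N\simeq\tilde Y$, this cover is simply connected and $\Q$-acyclic. The retraction shows that $\pi_1M$ contains $\pi_1Y$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{BM} L. Bartholdi and R. Mikhailov, \emph{Every countable group embeds in a group of type $FP_n$}, arXiv:2609.37562 (2026).

\bibitem{BDH} G. Baumslag, E. Dyer and A. Heller, \emph{The topology of discrete groups}, J. Pure Appl. Algebra 16 (1980), 1--47.

\bibitem{BB} M. Bestvina and N. Brady, \emph{Morse theory and finiteness properties of groups}, Invent. Math. 129 (1997), 445--470.

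\bibitem{Br82} K. S. Brown, \emph{Complete Euler characteristics and fixed-point theory}, J. Pure Appl. Algebra 24 (1982), 103--121.

\bibitem{Br87} K. S. Brown, \emph{Finiteness properties of groups}, J. Pure Appl. Algebra 44 (1987), 45--75.

\bibitem{CM} I. Chatterji and G. Mislin, \emph{Hattori--Stallings trace and Euler characteristics for groups}, in Geometric and cohomological methods in group theory, London Math. Soc. Lecture Note Ser. 358, 2009.

\bibitem{Dav} M. W. Davis, \emph{The geometry and topology of Coxeter groups}, Princeton University Press, 2008.

\bibitem{DJW} M. W. Davis, T. Januszkiewicz and S. Weinberger, \emph{Relative hyperbolization and aspherical bordisms}, J. Differential Geom. 58 (2001), 535--541.

\bibitem{DV} E. Dyer and A. T. Vasquez, \emph{Some small aspherical spaces}, J. Austral. Math. Soc. 16 (1973), 332--352.

\bibitem{Hat} A. Hatcher, \emph{Algebraic topology}, Cambridge University Press, 2002.

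\bibitem{Hue} J. Huebschmann, \emph{Cohomology theory of aspherical groups and of small cancellation groups}, J. Pure Appl. Algebra 14 (1979), 137--143.

\bibitem{PK} P. H. Kropholler, \emph{On groups of type $FP_\infty$}, J. Pure Appl. Algebra 90 (1993), 55--67.

\bibitem{RK} R. Kropholler, \emph{Constructing groups of type $FP_2$ over fields but not over the integers}, arXiv preprint (2021).

\bibitem{Le05} I. J. Leary, \emph{On finite subgroups of groups of type VF}, Geom. Topol. 9 (2005), 1953--1976.

\bibitem{Le13} I. J. Leary, \emph{A metric Kan--Thurston theorem}, J. Topol. 6 (2013), 251--284.

\bibitem{Le18a} I. J. Leary, \emph{Uncountably many groups of type $FP$}, Proc. London Math. Soc. 117 (2018), 246--276.

\bibitem{Le18b} I. J. Leary, \emph{Subgroups of almost finitely presented groups}, Math. Ann. 372 (2018), 1383--1391.

\bibitem{LN01} I. J. Leary and B. E. A. Nucinkis, \emph{Bounding the orders of finite subgroups}, Publ. Mat. 45 (2001), 259--264.

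\bibitem{LN03} I. J. Leary and B. E. A. Nucinkis, \emph{Some groups of type VF}, Invent. Math. 151 (2003), 135--165.

\bibitem{Mau} C. R. F. Maunder, \emph{A short proof of a theorem of Kan and Thurston}, Bull. London Math. Soc. 13 (1981), 325--327.

\bibitem{Min} M. L. Minsky, \emph{Computation: finite and infinite machines}, Prentice-Hall, 1967.

\bibitem{OAI} OpenAI, \emph{A universal group of type $F_\infty$}, preprint (2026), github.com/openai/math.

\bibitem{Sap} M. Sapir, \emph{A Higman embedding preserving asphericity}, J. Amer. Math. Soc. 27 (2014), 1--42.

\bibitem{SW} P. Scott and C. T. C. Wall, \emph{Topological methods in group theory}, in Homological group theory, London Math. Soc. Lecture Note Ser. 36, 1979, 137--203.

\end{thebibliography}

\end{document}
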